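# Sharp global well-posedness of the cubic NLS for non-decaying data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the focusing and defocusing cubic NLS on the line globally for all data in $H^s_{\rm ul}$, $s>0$, and in particular for all bounded Hölder data. This fails for $s=0$. We also determine exactly which modulation spaces $M^s_{\infty,r}$, $r<\infty$, carry a global flow, and we prove global well-posedness in the Wiener algebra of almost periodic functions.

## 1. Introduction

Consider
$$iq_t+q_{xx}=2\sigma|q|^2q,\qquad x\in\mathbb R,\quad\sigma=\pm1. \tag{NLS}$$
Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$. Let $\Box_k$ be the Fourier multiplier $\chi(\xi-k)$, and put
$$\|f\|_{H^s_{\rm ul}}=\sup_y\|\chi(\cdot-y)f\|_{H^s},\qquad \|f\|_{M^s_{\infty,r}}=\big\|\langle k\rangle^s\|\Box_kf\|_\infty\big\|_{\ell^r}.$$
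We omit $s$ when $s=0$.

### Previous results

For decaying data, (NLS) is globally well-posed in $H^s(\mathbb R)$, $s>-\frac12$, by Harrop-Griffiths, Killip and Vişan [7]. The problem for bounded data was raised by Dodson, Soffer and Spencer [5], and for $M^s_{\infty,r}$ by Klaus [8]. The best results I know are these.

- Kotani, Wang, Xu and Zhang [11] obtain, for both signs, global solutions for $W^{5,\infty}$ data and global well-posedness in $M^5_{\infty,1}$.
- Klaus [9] proves global well-posedness of the *defocusing* equation in $M_{\infty,1}$, which contains $C^s_b$ for $s>1$. He leaves the focusing case open.
- Athanassoulis [1] treats the focusing case for bounded data with $f'\in L^2$.
- Oh [13] proves local well-posedness in $\mathcal A=\{\sum c_\xi e^{i\xi x}:\sum|c_\xi|<\infty\}$. As noted in [9], the result there does not give global persistence in $\mathcal A$.

### New results

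All statements hold for both signs. Let $S_t$ be the flow on $C_b^\infty$. It is global by [11], and we reprove this along the way.

**Theorem 1.** Let $s>0$ and $f\in H^s_{\rm ul}$. There is a unique $q\in C(\mathbb R;H^{-1/2}_{\rm ul})$ with the following property. Whenever $f_n\in C_b^\infty$ is bounded in $H^s_{\rm ul}$ and $f_n\to f$ in $\mathcal D'$, we have $S_tf_n\to q(t)$ in $H^{-1/2}_{\rm loc}$, locally uniformly in $t$. The map $f\mapsto q$ is continuous.

This fails for $s=0$. For each $T>0$ there are $f_n\in1+C_c^\infty$ with $f_n\to1$ uniformly and $S_Tf_n\to-S_T1$ in $\mathcal D'$.

**Theorem 2.** Let $1\le r<\infty$. Suppose that
$$r\le2\text{ and }s\ge0,\qquad\text{or}\qquad r>2\text{ and }s>\tfrac12-\tfrac1r. \tag{1}$$
Then $S_t$ extends uniquely to a global continuous flow on $M^s_{\infty,r}$. The solution map into $C([-T,T];M^s_{\infty,r})$ is Lipschitz on bounded sets.

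If (1) fails, then for each $T>0$ there are trigonometric polynomials $f_n\to1$ in $M^s_{\infty,r}$ with $S_Tf_n\to-S_T1$ in $\mathcal D'$.

This includes the focusing equation in $M_{\infty,1}$. The endpoint space $M_{\infty,2}$ contains every sum of an $L^2(\mathbb R)$ function and finitely many periodic $L^2$ functions with arbitrary periods.

**Corollary 3.** (NLS) is globally well-posed in $\mathcal A$.

In $M_{\infty,1}$ and its subspaces, our solutions are the usual mild solutions. For rougher data, "solution" means the unique limit of smooth solutions, as in [6, 7].

Theorem 1 follows from a result in invariant spaces. Fix $0\le\alpha<1$ and put
$$\mu(\xi)=\int_0^\xi\langle v\rangle^{-\alpha}dv,\qquad \xi_k=\mu^{-1}(k),\qquad h_k=\langle\xi_k\rangle^\alpha.$$
Let $P_k$ be the multiplier $\chi(\mu(\xi)-k)$, as in Gröbner's $\alpha$-modulation spaces. With $\|f\|_{[L]}=\sup_y\|f\|_{L^2(y,y+L)}$, define for $R\ge1$
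$$c_k(f,R)=h_k^{-1}\|P_kf\|_{[h_kR]}^2,\qquad N_R(f)^2=\sum_kc_k(f,R).$$
Let $X^\alpha$ be the Banach space with norm $N_1$. Finite sums of the $P_kf$ show that $C_b^\infty$ is dense in it. Call a bounded set *tight* if $\sum_{|k|>n}c_k(f,1)\to0$ uniformly on it.

**Theorem 4.** $S_t$ extends uniquely to a global continuous flow on $X^\alpha$. If $(f_n)$ is tight and $f_n\to f\in X^\alpha$ in $\mathcal D'$, then $S_tf_n\to S_tf$ in $\mathcal D'$, locally uniformly in $t$.

### Method

The starting point is an idea of Grudsky and Rybkin [6], who solve KdV for data that are essentially arbitrary at $-\infty$. They build the symbol of their Hankel operator from Weyl functions and move it to a contour *above the spectrum*. There it is insensitive to the spectral type and continuous under local convergence of the data. Hence all approximating solutions have the same limit.

We likewise use Weyl functions only above the spectrum. Since our data decay at neither end, we replace the inversion of the Hankel operator by a Liouville argument for the corresponding factorization (§6). An induction on scales (§4) keeps the Weyl functions small, and this is why the sign $\sigma$ plays no role.

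Several other ideas are borrowed.

- Our positive density is of the type used in Kotani theory [10].
- Klaus [9] uses related sums of squares, together with large windows and scaling.
- Local smoothing from microscopic conservation laws is from [7].
- Galilean boosts of conserved quantities are used in [14].
- Entire transfer matrices are used in a similar role in [2].

## 2. Function spaces

Put $\theta=\alpha/2<\frac12$. Unless stated otherwise, implicit constants and the small constant $\varepsilon$ depend only on $\alpha$ and $\chi$. By time reversal it suffices to consider $t\ge0$.

We use the following standard facts (see [8, 9]). The space $M_{\infty,1}$ is a Banach algebra containing $C_b^2$. The group $e^{it\partial^2}$ is strongly continuous on $M^s_{\infty,r}$ for $r<\infty$. For $s\ge0$,
$$\|fg\|_{M^s_{\infty,r}}\lesssim_s\|f\|_{M^s_{\infty,r}}\|g\|_{M_{\infty,1}}+\|f\|_{M_{\infty,1}}\|g\|_{M^s_{\infty,r}}.\tag{2}$$
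Consequently $C_b^\infty$ data have a unique *smooth solution*, of class $C^\infty_tC_b^\infty$, for as long as the $M_{\infty,1}$ norm stays bounded.

We have $\xi_{k+1}-\xi_k\sim h_k\sim\langle k\rangle^{\alpha/(1-\alpha)}$ and $\langle\xi_k\rangle\sim\langle k\rangle h_k$. Put $D_{kj}=\langle(\xi_j-\xi_k)/h_k\rangle$. Then
$$D_{kj}\gtrsim\langle k-j\rangle\max(1,h_j/h_k),\qquad D_{kj}^\alpha\gtrsim h_j/h_k.\tag{3}$$
The first bound follows by summing the spacings, and the second from $\langle\xi_j\rangle\le2\langle\xi_k\rangle D_{kj}$.

Let $K(k)=\langle k\rangle^{\alpha-2}$. Then $K\in\ell^1$ and $K*K\lesssim K$.

Let $\nu$ be a point mass in time or Lebesgue measure $dt$ on $[0,1]$. For $L\ge1$ set
$$\|f\|_{\nu,L}^2=\sup_y\int\!\!\int_y^{y+L}|f|^2dx\,d\nu .$$
Suppose a symbol $b$ satisfies $|b^{(l)}|\le b_jh_j^{-l}$ on $[\xi_{j-2},\xi_{j+2}]$ for $l\le2$. Then
$$\|b(-i\partial)f\|_{\nu,L}^2\lesssim\sum_jb_j^2\|P_jf\|_{\nu,L}^2.\tag{4}$$
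Indeed, $b$ acts on $P_jf$ by a kernel of $L^1$ norm $O(b_j)$. To sum the pieces, multiply by $w((x-y)/L)$, where $w$ is Schwartz, $|w|\ge1$ on $[0,1]$, and $\hat w$ is supported in $[-1,1]$. The Fourier supports then have bounded overlap, and Plancherel's theorem gives (4).

Let $\Lambda_{\xi,h}$ be the multiplier $\langle(\cdot-\xi)/h\rangle$, let $\Lambda_k=\Lambda_{\xi_k,h_k}$, and let $f^\lambda=\lambda^{-1}f(\cdot/\lambda)$.

**Lemma 5.**

(a) $h_k^{-1}\|\Lambda_k^{-\theta}f\|_{[1]}^2\lesssim N_1(f)^2$. If $h\ge1$ and $|\xi|\le3h$, then $h^{-1}\|\Lambda_{\xi,h}^{-\theta}f\|^2_{[1]}\lesssim h^{\alpha-1}N_1(f)^2$.

(b) We have
$$h_k^{-1}\|\Lambda_k^{\theta-1}f\|^2_{[h_kR]}\lesssim(K*c(f,R))_k,\qquad \|\Lambda_k^{\theta-1}f\|^2_{\nu,1}\lesssim\sum_jK(k-j)\|P_jf\|_{\nu,1}^2.$$

(c) If $\lambda\ge1$ and $R'\ge\lambda^{1+\alpha}R$, then
$$N_{R'}(f^\lambda)^2\lesssim\frac{R'}{\lambda^2R}N_R(f)^2.$$
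For fixed $\lambda$, the map $f\mapsto f^\lambda$ and its inverse are bounded on $X^\alpha$ and preserve tightness.

*Proof.* For $\Lambda_k^s$, estimate (4) holds with $b_j\sim D_{kj}^s$. Together with (3) and
$$\|P_jf\|^2_{[h_kR]}\lesssim\max(h_j,h_k)\,c_j(f,R),$$
this gives (b) and the first part of (a). For the second part of (a), use $h\langle(\zeta-\xi)/h\rangle\gtrsim\langle\zeta\rangle$, which allows $b_j^2\sim h^\alpha/h_j$.

For (c), write $P_kf^\lambda=(P_k^\lambda f)^\lambda$, where $P_k^\lambda$ has symbol $\chi(\mu(\xi/\lambda)-k)$. Write $j\sim k$ if the symbols of $P_j$ and $P_k^\lambda$ overlap. In that case $h_k\lesssim h_j\lesssim\lambda^\alpha h_k$. Each $j$ is related to $O(1)$ indices $k$, and each $k$ to $O(\lambda)$ indices $j$.

The length $L=h_kR'/\lambda$ satisfies $L\ge1$ and $L\gtrsim h_jR$. So (4), applied to $\sum_{j\sim k}P_jf$, gives
$$c_k(f^\lambda,R')=\frac{\|P_k^\lambda f\|_{[L]}^2}{\lambda h_k}\lesssim\frac{L}{\lambda h_kR}\sum_{j\sim k}c_j(f,R).$$
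Conversely, covering long windows by short ones gives $c_j(f,1)\lesssim\lambda^2\sum_{k\sim j}c_k(f^\lambda,1)$. These two bounds prove (c). ∎

By (a) with $k=0$, we have $X^\alpha\subset H^{-\theta}_{\rm ul}$. By Bernstein's inequality, $X^0=M_{\infty,2}$. Moreover
$$c_k(f,1)\lesssim\|P_kf\|_{[1]}^2\lesssim_s\langle k\rangle^{-2s/(1-\alpha)}\|f\|^2_{H^s_{\rm ul}}.$$
Hence
$$\text{bounded subsets of }H^s_{\rm ul}\text{ are tight in }X^\alpha\text{ if }2s>1-\alpha.\tag{5}$$

## 3. Weyl functions above the spectrum

(NLS) is the compatibility condition of $\psi_x=U\psi$ and $\psi_t=V\psi$, where
$$U=\begin{pmatrix}-iz&q\\ \sigma\bar q&iz\end{pmatrix},\qquad V=2zU+\begin{pmatrix}-i\sigma|q|^2&iq_x\\-i\sigma\bar q_x&i\sigma|q|^2\end{pmatrix}.$$
The ratio $m=\psi_1/\psi_2$ obeys
$$m_x=-2izm+q-\sigma\bar qm^2,\tag{6}$$
$$m_t=2zm_x-2i\sigma|q|^2m+iq_x+i\sigma\bar q_xm^2.\tag{7}$$

We first take $z=\pm i/2$. For given $\nu$ and $L$, put
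$$|f|_s^2=\sup_y\int\sum_{y\le n\le y+L}\|\chi(\cdot-n)f\|_{H^s}^2\,d\nu.$$
A classical multiplier of order $l$ maps $|\cdot|_s$ to $|\cdot|_{s-l}$, uniformly in $\nu$ and $L$, because its kernel is smooth and rapidly decreasing off the origin. In particular $|f|_s\sim\|\langle\partial\rangle^sf\|_{\nu,L}$.

Since $1-\theta>\frac12$, we have $H^{1-\theta}\cdot H^s\subset H^s$ for $|s|\le1-\theta$. We apply this on each unit cell, with either factor measured in its uniformly local norm.

**Lemma 6.** Let $\|q\|_{H^{-\theta}_{\rm ul}}\lesssim\varepsilon$, uniformly in time. The equations
$$m_\pm=(\partial\mp1)^{-1}(q-\sigma\bar qm_\pm^2)$$
have unique small solutions, and $\|m_\pm\|_{H^{1-\theta}_{\rm ul}}\lesssim\varepsilon$. Moreover:

(a) For $|s|\le1-\theta$, we have $|m_\pm-(\partial\mp1)^{-1}q|_{s+1}\lesssim\varepsilon^2|q|_s$, and hence $|m_\pm|_{s+1}\lesssim|q|_s$.

(b) The difference $d=m_+-m_-$ satisfies $|d|_{1-\theta}\lesssim|q|_{\theta-1}$.

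(c) For two sequences of such potentials and either choice of sign, $q_n-\tilde q_n\to0$ in $\mathcal D'$ if and only if $m_\pm[q_n]-m_\pm[\tilde q_n]\to0$ pointwise.

*Proof.* The product estimate gives a contraction in $H^{1-\theta}_{\rm ul}$, and it also gives (a).

Next, $(\partial-1)d=2m_--\sigma\bar q(m_++m_-)d$. Thus $|d|_{1-\theta}\lesssim|m_-|_{\theta}+\varepsilon^2|d|_{1-\theta}$, which gives (b).

For (c), pass to a subsequence along which $q_n\rightharpoonup q$ in $H^{-\theta}_{\rm loc}$ and $m[q_n]\rightharpoonup m$ in $H^{1-\theta}_{\rm loc}$. By Rellich's theorem, $m[q_n]\to m$ pointwise and $m[q_n]^2\to m^2$ in $H^\theta_{\rm loc}$. Hence $m=m[q]$. Argue likewise for $\tilde q_n$. It remains to see that $q\mapsto m[q]$ is injective. If $m[q]=m[\tilde q]=m$, then $q-\tilde q=\sigma m^2\overline{(q-\tilde q)}$, which forces $q=\tilde q$ because $m$ is small. ∎

Define
$$W=1-\sigma m_+\bar m_-,\quad \gamma=\frac2W-1,\quad g_+=\frac{m_+}W,\quad g_-=\frac{m_-}{\overline W},\quad p=g_+-g_-.$$
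The functions $\gamma$ and $g_\pm$ are diagonal Green's functions. They are the counterparts of the analytic part of the reflection coefficient in [6]. Define also
$$E=\sum_{n\ge1}\sigma^{n-1}|m_+^n-m_-^n|^2,\qquad \Delta=\sum_{n\ge1}\sigma^n(m_+^{n+1}-m_-^{n+1})\overline{(m_+^n-m_-^n)},$$
$$J=2\operatorname{Im}(q\bar\Delta)-2\sigma\operatorname{Im}\gamma .$$
Since $m_\pm$ are small, $E\sim|d|^2$ for both signs $\sigma$.

**Lemma 7.** If $q$ is also a smooth solution, then $m_\pm$ satisfies (7) with $z=\pm i/2$, and
$$E_t+J_x=0,\qquad ip_t+p_{xx}=4\sigma|q|^2p-2\sigma q^2\bar p.\tag{8}$$

*Proof.* By the implicit function theorem and (6), $m_\pm$ is smooth with bounded derivatives. Let $w$ be the difference of the two sides of (7). Compatibility gives $(\partial\mp1)w=-2\sigma\bar qm_\pm w$, so $w=0$ by the contraction estimate.

Put $b_\pm=m_\pm/(1-\sigma|m_\pm|^2)$ and $\rho_\pm=\bar m_\pm b_\pm$, and write $'$ for $\partial_x$. From (6) and (7),
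$$b_\pm'=(1+2\sigma\rho_\pm)(q\pm b_\pm),$$
$$\partial_t\rho_\pm=-2\operatorname{Im}(q'\bar b_\pm)\mp2(1+2\sigma\rho_\pm)\operatorname{Im}(q\bar b_\pm)=-2\operatorname{Im}(q\bar b_\pm)',$$
$$W'=-\sigma W(q\bar m_-+\bar qm_+),\qquad W_t=iW'-i\sigma W(q'\bar m_--\bar q'm_+).$$
With $\gamma_+=\gamma$ and $\gamma_-=\bar\gamma$, it follows that
$$g_\pm'=\pm g_\pm+q\gamma_\pm,\qquad\gamma_\pm'=2\sigma(q\bar g_\mp+\bar qg_\pm),\tag{9}$$
$$\partial_tg_\pm=\pm ig_\pm'-2i\sigma|q|^2g_\pm+iq'\gamma_\pm,\qquad\gamma_t=2i\big[\gamma+\sigma(q\bar g_--\bar qg_+)\big]'.$$
Summing the geometric series gives
$$E=\rho_++\rho_--\sigma\operatorname{Re}(\gamma-1),\qquad\Delta=b_++b_--g_+-g_-,$$
and the first identity in (8) follows. The formulas above also give
$$(i\partial_t+\partial_x^2)g_\pm=4\sigma|q|^2g_\pm+2\sigma q^2\bar g_\mp,$$
which implies the second. ∎

Now let $z=(-\xi+ih)/2$ with $h\ge1$. Set
$$q^{\xi,h}(x)=h^{-1}e^{-i\xi x/h}q(x/h),\qquad m_\pm(x;z)=e^{i\xi x}m_\pm[q^{\xi,h}](hx).$$
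Note that
$$\|\langle\partial\rangle^sq^{\xi,h}\|^2_{\nu,hL}=h^{-1}\|\Lambda_{\xi,h}^sq\|^2_{\nu,L}.\tag{10}$$

Suppose $N_1(q)\le\varepsilon$. By Lemma 5(a), $m_\pm(\cdot;z)$ is defined at every $z_k=(-\xi_k+ih_k)/2$ and throughout the truncated sector
$$\Omega=\{(-\xi+ih)/2:\ h\ge1,\ |\xi|\le3h\}.$$
By Galilean and scaling covariance, $m_+$ solves (6) and (7) at $z$, and $m_-$ solves them at $\bar z$.

Let $E_k(x)=h_k^2E[q^{\xi_k,h_k}](h_kx)$, and define $J_k$ in the same way. Then
$$(\partial_t+2\xi_k\partial_x)E_k+h_k\partial_xJ_k=0.\tag{11}$$

**Lemma 8.** Let $\sup_tN_1(q)\le\varepsilon$ and $B_k=\|\Lambda_k^{\theta-1}q\|^2_{\nu,L}$. Let $\phi(x)$ be supported in an interval of length $O(L)$, with $\|\phi\|_{C^1}\lesssim1$. Then
$$\|E_k^{1/2}\|^2_{\nu,L}\lesssim B_k,\qquad\|P_kq\|^2_{\nu,L}\lesssim\|E_k^{1/2}\|^2_{\nu,L}+\varepsilon^4B_k,\qquad\int\Big|\int\phi J_k\,dx\Big|d\nu\lesssim B_k.$$

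*Proof.* By (10) we may argue at $z=i/2$, with windows of length $h_kL$.

Lemma 6(a) gives $|d-2(\partial^2-1)^{-1}q|_0\lesssim\varepsilon^2|q|_{\theta-1}$. Since $E\sim|d|^2$ and $\|P_kq\|_{\nu,L}\lesssim\|\Lambda_k^{-2}q\|_{\nu,L}$, the first two bounds follow.

For the flux, the term $|\operatorname{Im}\gamma|\lesssim|m_+m_-|$ is controlled by Lemma 6(a). Also $\Delta=|d|^2G$, where $G$ is a convergent power series in $m_\pm,\bar m_\pm$ and so is bounded in $H^{1-\theta}_{\rm ul}$. Therefore
$$\Big|\int\chi(\cdot-n)\phi q\bar\Delta\,dx\Big|\lesssim\sum_{|l-n|\le1}\|\chi(\cdot-l)d\|^2_{H^{1-\theta}}.$$
Sum over $n$ and use Lemma 6(b). ∎

## 4. A priori bounds

**Proposition 9.** Let $q$ be a smooth solution on $[0,T]$ with $N_1(q(t))\le\varepsilon$ throughout.

(a) If $R\ge\max(1,T)$, then $c(q(t),R)\lesssim K*c(q(0),R)$ termwise. In particular $N_R(q(t))\lesssim N_R(q(0))$.

(b) If $T=1$, then $\|P_kq\|^2_{dt,1}\lesssim(K*c(q(0),1))_k$.

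*Proof.* Fix $0\le\phi\in C_c^\infty$ with $\phi=1$ on $[0,1]$. Write $c^*(t)=K*c(q(t),R)$.

(a) By (11), Lemma 8 and Lemma 5(b),
$$\Big|\frac d{dt}\int\phi\Big(\frac{x-y-2\xi_kt}{h_kR}\Big)E_k\,dx\Big|=\frac1R\Big|\int\phi'\Big(\frac{x-y-2\xi_kt}{h_kR}\Big)J_k\,dx\Big|\lesssim\frac{h_k}Rc_k^*(t).$$
Integrate in time, take the supremum over $y$, and use Lemma 8 again:
$$c_k(q(t),R)\lesssim c_k^*(0)+\varepsilon^4c_k^*(t)+\frac1R\int_0^tc_k^*(t')\,dt'.$$
Convolve with $K$ and use $K*K\lesssim K$. Absorbing the $\varepsilon^4$ term and applying Gronwall's inequality gives $c^*(t)\lesssim c^*(0)$.

(b) Take $R=1$, and let $\ell_k=\|P_kq\|^2_{dt,1}$, a bounded sequence. Fix a large constant $k_0$. For $|k|\le k_0$, part (a) gives $\ell_k\lesssim_{k_0}c_k^*(0)$.

For $|k|>k_0$, let $\varphi$ be the compactly supported function with
$$\varphi'(x)=\phi(x-y)-|\xi_k|^{-1}\phi\big((x-y)/|\xi_k|\big).$$
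It is $O(1)$ and its support has length $O(|\xi_k|)$. By (11),
$$2\xi_k\iint\varphi'E_k=\Big[\int\varphi E_k\Big]_{t=0}^{t=1}-h_k\iint\varphi'J_k.$$
By (a) and Lemma 5(b), $\|\Lambda_k^{\theta-1}q(t)\|^2_{[|\xi_k|]}\lesssim|\xi_k|c_k^*(0)$. By Lemma 8, the boundary terms and the terms containing the wide bump are therefore $O(|\xi_k|c_k^*(0))$. The remaining flux term is $O(h_k(K*\ell)_k)$.

Since $h_k/|\xi_k|\lesssim1/k_0$, we obtain for all $k$
$$\ell_k\le C_{k_0}c_k^*(0)+C(\varepsilon^4+k_0^{-1})(K*\ell)_k.$$
Convolve with $K$ and absorb the last term. ∎

The next step removes the smallness assumption. Part (a) is restarted from time zero at every stage, so its constant does not accumulate.

**Proposition 10.** Given $A,T>0$, there is $\lambda\ge1$ with the following property. Every smooth solution with $N_1(q(0))\le A$ satisfies $N_1(q(t)^\lambda)\le\varepsilon$ for all $t\le T$ in its interval of existence.

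*Proof.* Recall that $\tau\mapsto q(\tau/\lambda^2)^\lambda$ is a solution. Let $\delta=c\varepsilon^2/A^2$ with $c$ small, and put
$$\lambda_n=\big(n!\max(1,\delta^{-1})\big)^{1/(1-\alpha)}.$$
We show by induction that $N_1(q(t)^{\lambda_n})\le\varepsilon$ for $t\le n\delta$. For $n=0$, use Lemma 5(c) with $R=1$ and $R'=\lambda_0^2\delta$.

Assume the claim for $n$, and put $R=(n+1)\delta\lambda_n^2\ge\lambda_n^{1+\alpha}$. Proposition 9(a) and Lemma 5(c) give
$$N_R(q(t)^{\lambda_n})^2\lesssim N_R(q(0)^{\lambda_n})^2\lesssim A^2R/\lambda_n^2,\qquad t\le n\delta.$$
Put $R'=\delta\lambda_{n+1}^2=(\lambda_{n+1}/\lambda_n)^{1+\alpha}R$. A second application of Lemma 5(c) gives
$$N_{R'}(q(t)^{\lambda_{n+1}})^2\lesssim A^2\delta=c\varepsilon^2,\qquad t\le n\delta.$$
The constant here is independent of $n$.

After rescaling by $\lambda_{n+1}$, the interval $[n\delta,(n+1)\delta]$ has length $R'$. So Proposition 9(a) extends the last bound to this interval, with a larger fixed constant, for as long as $N_1(q(t)^{\lambda_{n+1}})\le\varepsilon$. Since $N_1\le N_{R'}$ and $c$ is small, continuity in $t$ completes the induction. ∎

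## 5. Well-posedness in modulation spaces

In this section $\alpha=0$. Let $q,\tilde q$ be smooth solutions on $[0,T]$, $T\le1$, both with $N_1\le\varepsilon$ throughout. Put $\omega(k)=\langle k\rangle^{-3/2}$ and
$$a_k=\|\Box_kq\|_\infty+\|\Box_k\tilde q\|_\infty,\qquad v_k=\|\Box_k(q-\tilde q)\|_\infty,\qquad\beta=\|v\|_{\ell^2}.$$
Write $a^*=\omega*a$ and $v^*=\omega*v$. We claim that
$$a^*(t)\lesssim a^*(0),\qquad v^*(t)\lesssim v^*(0)+\beta(0)a^*(0).\tag{12}$$

Let $p_k$ and $\gamma_k$ be formed from $m_\pm(\cdot;z_k)$. By Galilean covariance, $p_k$ solves the second equation in (8). With $\partial_k=\partial_x-ik$, identity (9) gives
$$p_k=2(\partial_k^2-1)^{-1}q+\mathcal R_k,$$
$$\mathcal R_k=(\partial_k-1)^{-1}[q(\gamma_k-1)]-(\partial_k+1)^{-1}[q(\bar\gamma_k-1)].$$

By the embedding $H^{1/4}\subset L^4$, Lemma 6(a) and (4),
$$\|m_\pm(\cdot;z_k)\|^2_{L^4_{\rm ul}}\lesssim\|\Lambda_k^{-3/4}q\|_{[1]}^2\lesssim(\omega*a^2)_k\lesssim\varepsilon a_k^*.$$
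For differences, subtract the fixed point equations and use $L^1\subset H^{-3/4}$. At $z=i/2$ this gives
$$|m-\tilde m|_{1/4}\lesssim|q-\tilde q|_{-3/4}+\varepsilon^2|m-\tilde m|_0.$$
Applying it to the modulated potentials yields
$$\|(m_\pm-\tilde m_\pm)(\cdot;z_k)\|^2_{L^4_{\rm ul}}\lesssim(\omega*v^2)_k\le\beta v_k^*.$$

The function $\gamma-1$ vanishes to second order in $m_\pm$. Also $(\partial_k\mp1)^{-1}$ maps $L^1_{\rm ul}$ to $L^\infty$, and by (4) we have $\|q\|_{[1]}\lesssim\varepsilon$ and $\|q-\tilde q\|_{[1]}\lesssim\beta$. Hölder's inequality therefore gives $\|\mathcal R_k\|_\infty\lesssim\varepsilon^2a_k^*$ and
$$\|\mathcal R_k-\tilde{\mathcal R}_k\|_\infty\lesssim\varepsilon\beta a_k^*+\varepsilon(\varepsilon a_k^*\,\beta v_k^*)^{1/2}\lesssim Z_k,\qquad Z_k:=\varepsilon\beta a_k^*+\varepsilon^2v_k^*.$$
It follows that
$$\|p_k\|_\infty\lesssim a_k^*,\qquad\|p_k-\tilde p_k\|_\infty\lesssim v_k^*+Z_k,\qquad v_k\lesssim\|\Box_k(p_k-\tilde p_k)\|_\infty+Z_k.$$

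The right sides of the equations for $p_k$ and $\tilde p_k$ thus differ by $O(Z_k)$ in $L^1_{\rm ul}$. The operators $\Box_ke^{it\partial^2}:L^1_{\rm ul}\to L^\infty$ are uniformly bounded for $|t|\le1$. Duhamel's formula now gives
$$v_k(t)\lesssim v_k^*(0)+Z_k(0)+Z_k(t)+\int_0^tZ_k\,dt'.$$

Since $\|Z\|_{\ell^2}\lesssim\varepsilon^2\beta$, taking $\ell^2$ norms gives $\beta(t)\lesssim\beta(0)$. Convolving with $\omega$ instead, and using $\omega*\omega\lesssim\omega$, gives
$$\sup_tv_k^*\lesssim v_k^*(0)+\varepsilon\beta(0)\sup_ta_k^*.$$
Apply this first with one solution equal to zero, so that $v=a$ and $\beta\lesssim\varepsilon$. This gives the first bound in (12), and then the second follows.

**Proof of Theorem 2 under (1).** Condition (1) says precisely that the weighted sequence space $\ell^r_s$ embeds in $\ell^2$.

First let $s\le1-1/r$. Then convolution with $\omega$ is bounded on $\ell^r_s$. To see this, note that
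$$\langle k\rangle^s\omega(k-j)\langle j\rangle^{-s}\lesssim\omega(k-j)+\langle k\rangle^{s-3/2}\langle j\rangle^{-s}\mathbf 1_{|j|<|k|/2}.$$
By Hölder's inequality, the last kernel maps the unit ball of $\ell^r$ to sequences that are $O(\langle k\rangle^{-1/2-1/r}\log(2+|k|))$.

Given a bounded set of smooth data and a time $T$, rescale as in Proposition 10. Dilation is an isomorphism of $M^s_{\infty,r}$. Applying (12) on finitely many unit intervals gives uniform bounds and a Lipschitz estimate in $M^s_{\infty,r}$. The case $(s,r)=(0,1)$ shows that smooth solutions are global. Density of $C_b^\infty$ then gives the flow.

If $s>1-1/r$, then $M^s_{\infty,r}\subset M_{\infty,1}$. The result follows from the $M_{\infty,1}$ bound, (2) and Gronwall's inequality. ∎

## 6. The Weyl functions determine the limit

**Proposition 11.** Let $q_n,\tilde q_n$ be smooth solutions on $[0,1]$, with $N_1\le\varepsilon$ throughout, whose initial data form a tight set. If $q_n(0)-\tilde q_n(0)\to0$ in $\mathcal D'$, then $q_n(t_n)-\tilde q_n(t_n)\to0$ in $\mathcal D'$ for all $t_n\in[0,1]$.

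*Proof.* In Steps 1–3, $q$ is any of these solutions, and all bounds are uniform in $q$ and $t$.

*Step 1: factorization.* Let $\Phi_t=V|_{x=0}\Phi$ with $\Phi(0;z)=I$. Then $\Phi$ is entire in $z$, of order at most 2, and $\det\Phi=1$. It has the symmetry
$$\Phi(t;\bar z)=\Sigma\,\overline{\Phi(t;z)}\,\Sigma^{-1},\qquad\Sigma=\begin{pmatrix}0&1\\ \sigma&0\end{pmatrix}.$$
For $z\in\Omega$, put $z_+=z$, $z_-=\bar z$, and
$$Y(t)=\begin{pmatrix}1&m_+\\ \sigma\bar m_-&1\end{pmatrix}\Big|_{x=0},\qquad\tau_\pm(x,t)=\sigma\int_0^t\big(2z_\pm\bar qm_\pm-i\bar q_xm_\pm+i|q|^2\big)dt'.$$
A solution of the Lax pair with $\psi_1/\psi_2=m_\pm$ satisfies
$$\partial_t\log\psi_2=2iz_\pm^2+\partial_t\tau_\pm,\qquad\partial_x\log\psi_2=iz_\pm+\sigma\bar qm_\pm.$$
Hence $\partial_x\tau_\pm=\sigma[\bar qm_\pm]_0^t$, and, using the symmetry for the first column,
$$\Phi(t;z)=Y(t)\operatorname{diag}\Big(e^{-2iz^2t+\overline{\tau_-(0,t)}},\ e^{2iz^2t+\tau_+(0,t)}\Big)Y(0)^{-1}.\tag{13}$$

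*Step 2: $Y^{\pm1}$ and $\tau_\pm(0,t)$ are bounded on $\Omega$, and as $z\to\infty$ in $\Omega$ we have $Y\to I$ and $\tau_\pm(0,t)\to0$.*

By Lemma 5(a) and (10), $|q^{\xi,h}|_{-\theta}\lesssim\varepsilon h^{(\alpha-1)/2}$ at each time, with windows of length $h$. Indicators of intervals are uniformly bounded multipliers on $H^\theta$. So Lemma 6(a) gives
$$\|m_\pm\|_\infty\lesssim\varepsilon h^{(\alpha-1)/2},\qquad\sup_{0\le x\le1}\Big|\int_0^x\bar qm_\pm\Big|\lesssim h^{\alpha-1}.$$
The first bound proves the claims about $Y$. By the second, it suffices to treat $\int\phi\tau_\pm\,dx$, where $\phi\in C_c^\infty(0,1)$ and $\int\phi=1$.

Integrate by parts and substitute $2z_\pm m=i(m_x-q+\sigma\bar qm^2)$, where $m=m_\pm$. The terms $|q|^2$ cancel, leaving
$$\int\phi\tau_\pm\,dx=i\sigma\int_0^t\!\!\int\big(2\phi\bar qm_x+\sigma\phi\bar q^2m^2+\phi'\bar qm\big)dx\,dt'.$$
By Proposition 9(b) and (4), $\|q\|_{dt,1}\lesssim1$. By Lemma 6(a) with $s=0$, and since $|\xi|\le3h$, also $\|m_x\|_{dt,1}\lesssim1$.

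Split off $q_{>N}=\sum_{|k|>N}P_kq$ in the first term, and integrate the rest of that term by parts. This gives
$$\Big|\int\phi\tau_\pm\,dx\Big|\lesssim\|q_{>N}\|_{dt,1}+C_N\|m\|_\infty.$$
By Proposition 9(b) and tightness, $\|q_{>N}\|_{dt,1}\to0$ uniformly as $N\to\infty$. This completes Step 2.

*Step 3: a uniform bound on $\mathbb C$.* By (13) and the symmetry, $\|\Phi\|\lesssim e^{2|z|^2}$ on $\Omega$ and on its reflection in the real axis. Let $D$ be the complement of these two sets.

For large $z\in D$, we have $\operatorname{Re}z^2\ge\frac45|z|^2$ and $\operatorname{Re}z^4\gtrsim|z|^4$. So an entire function of order at most 2 is bounded in $D$ by its supremum on $\partial D$: multiply by $e^{-\eta z^4}$, use the maximum principle, and let $\eta\downarrow0$. Applying this to $e^{-3z^2}\Phi$ gives $\|\Phi\|\lesssim e^{3|z|^2}$ on $\mathbb C$.

*Step 4: Liouville's theorem.* By Montel's theorem, every subsequence of
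$$F_n=\Phi_n(t_n)\tilde\Phi_n(t_n)^{-1}$$
has a further subsequence converging to an entire function $F$ of order at most 2.

For fixed $z\in\Omega$, Lemma 6(c) gives $Y_n(0)^{-1}\tilde Y_n(0)\to I$. The factors $e^{\pm2iz^2t_n}$ in (13) therefore cancel in the limit:
$$F_n=Y_n(t_n)\operatorname{diag}\big(e^{\overline{\tau_{-,n}-\tilde\tau_{-,n}}},\ e^{\tau_{+,n}-\tilde\tau_{+,n}}\big)\tilde Y_n(t_n)^{-1}+o(1).\tag{14}$$
By Step 2, $F$ is bounded on $\Omega$ and tends to $I$ at infinity there. By the symmetry and the maximum principle of Step 3, $F$ is bounded on $\mathbb C$. Hence $F=I$, and so $F_n\to I$.

Multiply (14) on the right by $\tilde Y_n(t_n)$. The diagonal entries show that the diagonal factor tends to $I$. The off-diagonal entries then show that
$$m_{+,n}(0,t_n;i/2)-\tilde m_{+,n}(0,t_n;i/2)\to0.$$
The hypotheses are translation invariant, so the same holds at every $x$. Lemma 6(c) finishes the proof. ∎

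**Proof of Theorem 4.** Let $f_n,\tilde f_n\in C_b^\infty$ be tight sequences and fix $T$. Rescale by Proposition 10, and apply Propositions 9(a) and 11 on finitely many unit intervals. This shows that the orbits up to time $T$ form a tight set, and that for all $t_n\in[0,T]$,
$$f_n-\tilde f_n\to0\text{ in }\mathcal D'\quad\Longrightarrow\quad S_{t_n}f_n-S_{t_n}\tilde f_n\to0\text{ in }\mathcal D'.\tag{15}$$

Suppose that $f_n-\tilde f_n\to0$ in $X^\alpha$. Then (15) applies after arbitrary $n$-dependent translations. Since $P_k$ has a Schwartz kernel and the orbits are bounded in $H^{-\theta}_{\rm ul}$, we get
$$\sup_{t\le T}\|P_k(S_tf_n-S_t\tilde f_n)\|_\infty\to0\quad\text{for each }k.$$
By tightness, $S_tf_n-S_t\tilde f_n\to0$ in $C([0,T];X^\alpha)$.

Cauchy sequences are tight, so the solution map sends Cauchy sequences to Cauchy sequences. It therefore extends continuously and uniquely to $X^\alpha$. The group law and (15) pass to the extension by approximation. ∎

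**Proof of Theorem 1 for $s>0$.** Choose $\alpha\in[0,1)$ with $2s>1-\alpha$, and use (5) and Theorem 4. The solutions are bounded in $H^{-\theta}_{\rm ul}$, so Rellich's theorem upgrades convergence in $\mathcal D'$ to convergence in $H^{-1/2}_{\rm loc}$. Mollification provides an admissible sequence $f_n$, which gives uniqueness. ∎

## 7. Sharpness

**Failure in $L^\infty$.** We use multiphase geometric optics, as in [4]. Choose a real $\phi\in C_c^\infty(T,2T)$ with $\int_0^T\phi(2t)^2dt=\pi/4$. Fix $n$, and let $\kappa_0=0$ and $\kappa_j=2^j$ for $1\le j\le n$. Consider
$$(\partial_t+2\kappa_j\partial_y)A_j=-2i\sigma\Big(2\sum_{l=0}^n|A_l|^2-|A_j|^2\Big)A_j,$$
with $A_0(y,0)=1$ and $A_j(y,0)=n^{-1/2}\phi(-y/\kappa_j)$ for $j\ge1$.

The moduli $|A_j|$ are transported, and the phases are found by integration. So the solution is smooth with bounded derivatives on $[0,T]$. Since $\sum_{j\ge1}|A_j(0,t)|^2=\phi(2t)^2$,
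$$A_0(0,T)=-e^{-2i\sigma T}=-S_T1.$$

Set
$$u_N=\sum_jA_j(x/N,t)\,e^{i(N\kappa_jx-N^2\kappa_j^2t)}.$$
It solves (NLS) up to terms of size $N^{-2}$ and the cubic terms with amplitudes $A_j\bar A_lA_m$, $l\ne j,m$. The latter are nonresonant, because
$$(\kappa_j-\kappa_l+\kappa_m)^2-(\kappa_j^2-\kappa_l^2+\kappa_m^2)=2(\kappa_j-\kappa_l)(\kappa_m-\kappa_l)\ne0.$$
Each is removed by adding to $u_N$ a constant multiple of itself, with constant $O(N^{-2})$.

We have $\|B(\cdot/N)e^{i\xi\cdot}\|_{M_{\infty,1}}\lesssim\|B\|_{C_b^2}$. So the corrected function has norm $O_n(1)$ and residual $O_n(N^{-2})$ in $M_{\infty,1}$. Gronwall's inequality gives
$$\|S_Tu_N(0)-u_N(T)\|_\infty=O_n(N^{-2}).$$

As $N\to\infty$, $u_N(T)\to A_0(0,T)$ in $H^{-1}_{\rm loc}$. The functions $A_j(\cdot,0)$, $j\ge1$, have disjoint supports, so $\|u_N(0)-1\|_\infty\le n^{-1/2}\|\phi\|_\infty$. Taking $f_n=u_{N(n)}(0)$ with $N(n)$ large completes Theorem 1. ∎

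**Failure outside (1).** Molinet [12, Theorem 1.1] proves the following for Bourgain's flow [3] on $L^2(\mathbb R/2\pi\mathbb Z)$. If $f_n\rightharpoonup f$ and $\|f_n\|_2^2-\|f\|_2^2\to2\pi\kappa>0$, then
$$S_Tf_n\rightharpoonup e^{-4i\sigma\kappa T}S_Tf.$$

If (1) fails, $\ell^r_s$ does not embed in $\ell^2$. So there are finitely supported sequences $c^{(n)}$, supported in $|k|>n$, with $\|c^{(n)}\|_{\ell^2}^2=\pi/(4T)$ and $\|c^{(n)}\|_{\ell^r_s}\to0$. Taking $f_n=1+\sum_kc_k^{(n)}e^{ikx}$ completes Theorem 2. ∎

## 8. Proof of Corollary 3

The argument is of Wiener–Lévy type. The local existence time in $\mathcal A$ depends only on the norm [13], and $\mathcal A\subset M_{\infty,1}$. So it suffices to bound $\|S_tf\|_{\mathcal A}$ for $t\le T$.

Consider the complexified system
$$iq_t+q_{xx}=2\sigma q^2w,\qquad-iw_t+w_{xx}=2\sigma w^2q$$
on $M_{\infty,1}\times M_{\infty,1}$, with the sum norm. By Theorem 2, the solutions with data in
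$$\mathcal B=\{(g,\bar g):\|g\|_{\mathcal A}\le\|f\|_{\mathcal A}\}$$
are uniformly bounded up to time $T$. Composing finitely many Picard iterations gives $\rho>0$ such that, for $t\le T$, the solution map is holomorphic and uniformly bounded on the $3\rho$-neighbourhood of $\mathcal B$.

Write $f=\sum_{j=1}^dc_je^{i\eta_jx}+u$ with $\|u\|_{\mathcal A}\le\rho/10$. Let $G(\zeta,H)$ be the value at $x=0$ and time $t$ of the first component of the solution with data
$$\Big(\sum_jc_j\zeta_je^{i\eta_jx},\ \sum_j\bar c_j\zeta_j^{-1}e^{-i\eta_jx}\Big)+H.$$
It is bounded and holomorphic for $\|H\|<2\rho$ and $\zeta$ near the torus $\{|\zeta_j|=1\}$. Cauchy's estimates and polarization give
$$G=\sum_{l\in\mathbb Z^d}\sum_{n\ge0}\zeta^lG_{l,n}(H,\dots,H),\qquad\|G_{l,n}\|\le Ce^{-c|l|}(e/\rho)^n.$$
Here $G_{l,n}$ is $n$-linear, and $c,C>0$ do not depend on $t\le T$.

By translation invariance,
$$S_tf(x)=G\big((e^{i\eta_jx})_j,\ (u,\bar u)(\cdot+x)\big).$$
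Expand $u$ and $\bar u$ in exponentials, each of which has $M_{\infty,1}$ norm 1. This writes $S_tf$ as a sum of exponentials whose coefficients have total modulus at most
$$C\sum_{l,n}e^{-c|l|}(e/5)^n<\infty.\qquad∎$$
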